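\documentclass[reqno,centertags,12pt]{amsart}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\bb}{\mathbb}
\newcommand{\cc}{\mathcal}
\newcommand{\ca}{\mathrm{Cap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Widom factors for rectifiable sets and continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the Widom factors for $L_p$ extremal polynomials, $0<p\le\infty$, on any finite system of rectifiable Jordan arcs and curves and, more generally, of continua of finite length. No smoothness is required, and the measure may be any measure in the Szeg\H{o} class. For a connected set $K$ the limit is explicit, and $W_{\infty,n}(K)$ and $[W_{2,n}(\mu_K)]^2$ have the same limit. For arcs this equality was previously known in the analytic case. We also prove that the Chebyshev Widom factors of all continua are bounded by one absolute constant, which answers a question of Pommerenke, and we obtain the sharp lower bound for $W_{p,n}(\mu_K)$ on the real line for every $p$.
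\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\bb C$ be a non-polar compact set with capacity $\ca(K)$ and equilibrium measure $\mu_K$. We write $\Om$ for the unbounded component of $\overline{\bb C}\setminus K$ and $g_K$ for its Green function with pole at infinity. For a finite Borel measure $\mu$ on $K$ and $0<p<\infty$, and for an upper semicontinuous weight $w:K\to[0,\infty)$, the Widom factors are
\begin{align}
W_{p,n}(\mu)=\inf_P\frac{\|P\|_{L_p(\mu)}}{\ca(K)^n},\qquad
W_{\infty,n}(K,w)=\inf_P\frac{\|wP\|_K}{\ca(K)^n},
\end{align}
where $P$ runs over the monic polynomials of degree $n$. We denote either quantity by $W_{p,n}$ and a minimizing polynomial by $T_n$, and we put $W_{\infty,n}(K)=W_{\infty,n}(K,1)$. For $p<\infty$ we use $w$ for the density in the Lebesgue decomposition $d\mu=w\,d\mu_K+d\mu_s$. Set $w_p=w^{1/p}$ for $p<\infty$, $w_\infty=w$, and
\begin{align}
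\|f\|_p=\|w_pf\|_{L_p(\mu_K)},\qquad S_p=\exp\int\log w_p\,d\mu_K.
\end{align}

Widom \cite{Wid69} found the asymptotics of $W_{2,n}$ on systems of $C^{2+}$ arcs and curves, and of $W_{\infty,n}$ on systems of curves and on unions of real intervals. His conjecture for $W_{\infty,n}$ in the presence of general arcs turned out to be false \cite{TD91,TY15}. Alpan and Zinchenko \cite[Theorem~5.1]{AZ2} computed $\lim[W_{2,n}(\mu_K)]^2$ for a circular arc, noticed that
\begin{align}\label{question}
\lim_{n\to\infty}W_{\infty,n}(K)=\lim_{n\to\infty}\big[W_{2,n}(\mu_K)\big]^2
\end{align}
in that case, and asked whether \eqref{question} holds for every $C^{2+}$ arc. This became Conjecture~3.4 of \cite{CSZ22}. For the upper bound on such arcs see \cite{Alp22}.

Recently Buchecker, Eichinger, Rubin, and Wennman \cite{BERW} proved \eqref{question} for analytic arcs, together with asymptotics of $T_n$. They leave open arcs of lower regularity, exponents $p\ne2,\infty$, and systems of several arcs and curves. Other related results concern $p=2$ on a $C^{1+}$ arc \cite{Buc25}, all $p$ on a $C^{1+}$ Jordan region \cite{BEZ}, weights on a circular arc \cite{CERZ}, and $p=\infty$ on a piecewise Dini-smooth curve \cite{MRW}.

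We settle these three problems together. Call $K$ a \emph{rectifiable set} if $K=\partial\Om$, $K$ has finite length, and $K$ has finitely many components, none of which is a point. At almost every point of such a set, $\Om$ lies on one side of $K$ or on two opposite sides. Let $\te$ and $1-\te$ be the fractions of harmonic measure carried by the two sides, with $\te=1$ at one-sided points (see Section~\ref{Sec:Rect}). Define
\begin{align}\label{Mp}
M_p(a_1,a_2)=\|a_1+a_2e^{it}\|_{L_p(dt/2\pi)},\qquad
c_p(\te)=\inf_{a_1,a_2>0}\frac{M_p(a_1,a_2)}{a_1^{\te}a_2^{1-\te}}.
\end{align}
Our main result for a connected rectifiable set (Theorem~\ref{Thm:conn}) is that
\begin{align}\label{main}
\lim_{n\to\infty}W_{p,n}=S_p\,\cc E_p(K),\qquad \cc E_p(K):=\exp\int\log c_p(\te)\,d\mu_K,
\end{align}
for all $0<p\le\infty$ and all $\mu$, respectively $w$. Since $c_\infty(\te)=c_2(\te)^2=\te^{-\te}(1-\te)^{\te-1}$, this gives \eqref{question} for every rectifiable arc, curve, or tree. Formula \eqref{main} fails for some non-rectifiable Jordan curves.

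For several components we show that $W_{p,n}$ is asymptotically almost periodic and identify its limit points (Theorem~\ref{Thm:sys}). The limiting extremal problem that appears there extends the one found for a smooth arc and $p=\infty$ in \cite{BERW}. Unlike that paper, we obtain no rate of convergence.

The proof rests on an estimate that holds for every continuum. It implies
\begin{align}\label{pom}
W_{\infty,n}(K)\le C,\qquad n\in\bb N,
\end{align}
with an absolute constant $C$, which we do not try to optimize. Whether the Widom factors of a continuum must be bounded is a question of Pommerenke \cite[Problem~4.4]{Pom72}; see \cite{Bay26} for a recent discussion. (An unpublished counterexample has been attributed to Wrase. To our knowledge it was never verified, and \eqref{pom} rules it out.) Andrievskii proved the bound $O(\log n)$ in general, and boundedness was known for special classes such as quasidisks \cite{And17,AN19}.

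Our lower bounds use an averaging argument in the spirit of the inequalities of de Bruijn--Springer and Arestov \cite{dBS47,Are82}. The same argument proves the inequality for $W_{p,n}(\mu_K)$, $K\subset\bb R$, that was conjectured in the first open problem of \cite{AZ1} and verified in \cite[Corollary~3.4]{AZ2} for special sets and degrees.

The paper is organized as follows. Section~\ref{Sec:Cont} contains the proof of \eqref{pom}. Section~\ref{Sec:Rect} describes the boundary behavior of conformal maps for rectifiable sets. Lower bounds are proved in Section~\ref{Sec:Low}, trial polynomials are obtained by duality in Section~\ref{Sec:Up}, and the asymptotics are derived in Section~\ref{Sec:Asym}. We use \cite{Ran95} for potential theory and \cite{Dur70,Fis83} for Hardy spaces.

\section{Widom factors for continua}\label{Sec:Cont}

In this section $K$ is any continuum with more than one point, and $C,c$ are positive absolute constants. Let $\psi$ be the conformal map of $\{|\xi|>1\}$ onto $\Om$ with $\psi(\xi)\sim\ca(K)\xi$. We write $B(z,r)$ for a closed disc, $m$ for normalized arc length on the unit circle $\bb T$, and $\cc P_n$ for the polynomials of degree at most $n$. For a complex measure $\la$ on $K$ we put $\hat\la(a)=\int(a-z)^{-1}d\la(z)$, and $\la\perp\cc P_{n-1}$ means that $\la$ annihilates $\cc P_{n-1}$.

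Fix $n$. For $x\in\bb T$ and $z\in K$ set
\begin{align*}
a(x)=\psi(e^{1/n}x),\qquad \rho(x)=\dist(a(x),K),\qquad
\kappa(x,z)=\Big(\frac{\rho(x)}{|a(x)-z|}\Big)^3.
\end{align*}
Koebe's theorem, applied to $\psi$ and to $\psi^{-1}$, gives
\begin{align}\label{koebe}
\frac14\le\frac{\dist(\psi(\xi),K)}{(|\xi|-1)|\psi'(\xi)|}\le4,
\quad\text{hence}\quad
\big|\nabla\log|\psi(\xi)-z|\big|\le\frac4{|\xi|-1}.
\end{align}
Join $e^{1/n}x$ to $e^{1/n+it}x$ by two radial segments and an arc of radius $e^{1/n+|t|}$. Integrating along this path, we get
\begin{align}\label{dist}
c(1+n|t|)^{-8}\le\frac{|a(xe^{it})-z|}{|a(x)-z|}\le C(1+n|t|)^8,\qquad |t|\le\pi,\ z\in K.
\end{align}

The first lemma uses the classical polynomial kernels of Dzyadyk \cite{DS08}.

\begin{lemma}\label{Lem:point}
If $\la\perp\cc P_{n-1}$, then $|\hat\la(a(x))\psi'(e^{1/n}x)|\le Cn\int\kappa(x,z)\,d|\la|(z)$.
\end{lemma}
\begin{proof}
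Let $J(t)$ be the multiple of $(\sin(Nt/2)/\sin(t/2))^{18}$, $N=\lceil n/18\rceil$, with integral one over $[-\pi,\pi]$. It has degree at most $n/2$, and $\int J(t)(1+n|t|)^{16}dt\le C$. Write $a=a(x)$, $a_t=a(xe^{it})$, and for $z\in K$ put
\begin{align*}
Q(z)=\int_{-\pi}^\pi J(t)\frac{a_t-a}{a_t-z}\,dt=1-(a-z)\int_{-\pi}^\pi\frac{J(t)}{a_t-z}\,dt.
\end{align*}
The coefficient of $\xi^{-j}$ in $(\psi(\xi)-z)^{-1}$ is a polynomial in $z$ of degree $j-1$. So $Q$ extends to a polynomial of degree at most $n/2$ with $Q(a)=1$. Applying \eqref{dist} to a point of $K$ nearest to $a$ gives $|a_t-a|\le C(1+n|t|)^8\rho(x)$. A second application gives $|Q(z)|\le C\rho(x)/|a-z|$ on $K$.

Since $(1-Q(z)^2)/(a-z)\in\cc P_{n-1}$, we have $\hat\la(a)=\int Q(z)^2(a-z)^{-1}d\la(z)$. Finally, $|\psi'(e^{1/n}x)|\le4n\rho(x)$ by \eqref{koebe}.
\end{proof}

Integrating this estimate over $\bb T$ can cost a factor $\log n$. The next lemma shows that the loss comes from small sets.

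\begin{lemma}\label{Lem:part}
There is a partition of $\bb T$ into Borel sets $Y_k$, indexed by integers $k\ge-C$, such that
\begin{align}\label{part}
m(Y_k)\le C2^{-k},\qquad n\int_{Y_k}\kappa(x,z)\,dm(x)\le C\quad\text{for all }z\in K.
\end{align}
\end{lemma}
\begin{proof}
Let $d$ be the diameter of $K$, so that $\ca(K)\ge d/4$ and $\rho(x)\le3d$. For $z\in K$ let $\gamma(r)=\max_{B(z,r)}g_K$. We first recall why
\begin{align}\label{beur}
\gamma(R)\le C\mu_K(B(z,2R)),\qquad \mu_K(B(z,r))\le C(r/R)^{1/2}\mu_K(B(z,R))
\end{align}
for $0<r\le R\le3d$. Since $K$ is connected, the Beurling--Nevanlinna theorem \cite[Section~4.5]{Ran95} gives $\gamma(r)\le C(r/R)^{1/2}\gamma(R)$ for $R\le d/2$. The mean of $g_K$ over $\partial B(z,r)$ equals $\int_0^r\mu_K(B(z,t))\,dt/t$. Hence $\mu_K(B(z,r))\le\gamma(er)$, and by the Poisson inequality
\begin{align*}
\gamma(R)\le3\gamma(\delta R)+3\log(2/\delta)\,\mu_K(B(z,2R)),\qquad0<\delta<1.
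\end{align*}
A small absolute $\delta$ gives the first estimate in \eqref{beur} for $R\le d/2$. For larger $R$ it is trivial, as $\gamma(3d)\le C$. The second estimate follows from $\gamma(er)\le C(r/R)^{1/2}\gamma(R/2)$ when $2er\le R\le d$. The other cases follow by monotonicity and $\mu_K(B(z,d))=1$.

For $z\in\bb C$ define
\begin{align*}
I(z,r)=n\sup_{t\ge1}t^{-3}\mu_K(B(z,tr)),\qquad N(x)=I(a(x),\rho(x)),
\end{align*}
and let $Y_k=\{x:2^k\le N(x)<2^{k+1}\}$. Since $g_K(a(x))=1/n$, the first estimate in \eqref{beur}, at a point of $K$ nearest to $a(x)$, shows that $N(x)\ge c$. Thus only $k\ge-C$ occur. Treating $tr\le R$ and $tr>R$ separately, we also get
\begin{align}\label{I}
I(z,r)\le C(r/R)^{1/2}I(z,R),\qquad z\in K,\ 0<r\le R\le3d.
\end{align}

Fix $k$ and $z\in K$. For $l\ge1$ let $Y_{k,l}$ consist of those $x\in Y_k$ for which $2^{l-1}\rho(x)\le|a(x)-z|<2^l\rho(x)$. For such $x$, comparing discs centered at $z$ and at $a(x)$ shows that
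\begin{align*}
8^{-l-1}2^k\le I(z,\rho(x))\le8^{l+1}2^{k+1}.
\end{align*}
By \eqref{I}, the ratio of any two values of $\rho$ on $Y_{k,l}$ is at most $C2^{12l}$. These values therefore lie in at most $Cl$ intervals $[r,2r)$.

Let $Y\subset Y_{k,l}$ correspond to one such interval. On the set $\{e^sx:x\in Y,\ 1/n\le s\le2/n\}$ we have $|\psi'|\ge cnr$ and $|\psi-z|\le C2^lr$, by \eqref{koebe}. As $\psi$ is injective, comparing areas gives $m(Y)\le C4^l/n$. Consequently,
\begin{align*}
n\int_{Y_k}\kappa(x,z)\,dm(x)\le C\sum_{l\ge1}l\,4^l8^{-l}\le C.
\end{align*}
Now integrate this inequality with respect to $d\mu_K(z)$. Since $N(x)\le n\int\kappa(x,z)\,d\mu_K(z)$, we obtain $2^km(Y_k)\le C$.
\end{proof}

\begin{theorem}\label{Thm:cont}
There is an absolute constant $C$ such that for every continuum $K$, every $n\in\bb N$, and every $\la\perp\cc P_{n-1}$ on $K$,
\begin{align}\label{half}
\int_{\bb T}\big|\hat\la(\psi(e^{1/n}x))\,\psi'(e^{1/n}x)\big|^{1/2}dm(x)\le C\|\la\|^{1/2}.
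\end{align}
Moreover, $W_{\infty,n}(K)\le C$.
\end{theorem}
\begin{proof}
By the two lemmas and the Cauchy--Schwarz inequality, the integral over $Y_k$ is at most $C(2^{-k}\|\la\|)^{1/2}$. Summing over $k$ gives \eqref{half}.

By the Hahn--Banach theorem there is $\la\perp\cc P_{n-1}$ with $\|\la\|=1$ and $\int z^nd\la=\|T_n\|_K$. The function $H(\xi)=\xi^{n+1}\hat\la(\psi(\xi))\psi'(\xi)$ is analytic in $1<|\xi|\le\infty$, and $H(\infty)=W_{\infty,n}(K)$. Since $|H|^{1/2}$ is subharmonic, \eqref{half} bounds $H(\infty)$.
\end{proof}

\section{Rectifiable sets}\label{Sec:Rect}

From now on, except in Theorem~\ref{Thm:real}, $K$ is a rectifiable set with components $K_1,\dots,K_\ell$, and constants may depend on $K$. Let $\psi_j$ be the exterior conformal map of $K_j$. Since $K_j$ has finite length, $\psi_j$ extends continuously to $\bb T$ and $\psi_j'\in H^1$ \cite[Chapter~10]{Pom92}. In particular, $\psi_j$ is absolutely continuous on $\bb T$ and $\psi_j'\ne0$ a.e.

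Let $X$ be the disjoint union of $\ell$ unit circles, each with the measure $m$, and write $\psi$ for $\psi_j$ on and near the $j$-th circle. Then $\psi(X)=K$. For a function $F$ on $\Om$ we abbreviate $F(\psi(xe^\zeta))$ to $F(xe^\zeta)$, and $F(x)$ denotes the radial limit at $x\in X$. Functions on $K$ are regarded as functions on $X$ by composition with $\psi$.

\subsection*{The two sides of $K$}
For a.e.\ $x\in X$ we have $\psi'(x)\ne0$ and
\begin{align}\label{diff}
\psi(xe^\zeta)=\psi(x)+x\psi'(x)\zeta+o(|\zeta|),\qquad\zeta\to0,\ \Re\zeta\ge0.
\end{align}
Indeed, if the boundary function is differentiable at $x$, then $(\psi(\xi)-\psi(x))/(\xi-x)$ is in the Smirnov class and has continuous boundary values, so it is continuous up to the boundary.

A subset of $X$ is null if and only if its image has zero length. So for a.e.\ $x$, \eqref{diff} holds at every point of the fiber $\psi^{-1}(\psi(x))$. By Rouch\'e's theorem and the injectivity of $\psi$, the half-planes $\{x\psi'(x)\zeta:\Re\zeta>0\}$ belonging to different points of such a fiber are disjoint. Thus the fiber has at most two points, and if there are two, the numbers $x\psi'(x)$ point in opposite directions. Write the fiber as $\{x,\si x\}$ and let $X_2=\{x:\si x\ne x\}$. The involution $\si$ preserves null sets.

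The function $g_K\circ\psi$ extends harmonically across $X$, with radial derivative $b>0$. Harmonic measure at infinity is $d\om=b\,dm$, and its image under $\psi$ is $\mu_K$. Label the fiber of $z\in K$ measurably as $x_+,x_-$, where $x_-$ is absent at one-sided points, and define
\begin{align*}
\te(z)=\frac{b(x_+)/|\psi'(x_+)|}{\sum_{\psi(x)=z}b(x)/|\psi'(x)|}.
\end{align*}
For a function $f$ on $X$ put $f_\pm(z)=f(x_\pm)$, with $f_-=0$ at one-sided points. By the area formula,
\begin{align}\label{disint}
\int_Xf\,d\om=\int_K\big(\te f_++(1-\te)f_-\big)\,d\mu_K.
\end{align}

Call a compact set $E\subset X$ \emph{good} if $\si E=E$, its fibers are as above, \eqref{diff} holds uniformly on $E$, and the restrictions of $\psi'$, $\si$, and $\mathbf1_{X_2}$ to $E$ are continuous. By the theorems of Egorov and Lusin there are good sets of almost full measure, and we may require a given measurable function to be continuous on them. By compactness and \eqref{diff},
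\begin{align}\label{bilip}
\dist(x,\{y,\si y\})\le C_E|\psi(x)-\psi(y)|,\qquad x\in X,\ y\in E.
\end{align}
Introduce the local coordinate
\begin{align*}
\zeta_n(x,z)=\frac{n(z-\psi(x))}{x\psi'(x)}.
\end{align*}
The following facts are immediate from \eqref{diff} and \eqref{bilip}. The error terms are uniform as $n\to\infty$.
\begin{enumerate}[\rm(a)]
\item $m\{x\in E:\psi(x)\in B(z,r)\}\le C_Er$ for every disc $B(z,r)$.
\item If $y\in E$, $z\in K$, and $\zeta_n(y,z)=O(1)$, then $\Re\zeta_n(y,z)=o(1)$.
\item If $x,y\in E$ and both $\zeta_n(x,z)$ and $\zeta_n(y,z)$ are $O(1)$, then $x=y'e^{is/n}$ with $y'\in\{y,\si y\}$ and $s=O(1)$ real, and $\zeta_n(x,z)=\zeta_n(y',z)-is+o(1)$.
\end{enumerate}

\subsection*{The limiting problem}
For $\tau\ge0$ on $X$ with $\log\tau\in L_1(m)$, let $O[\tau]=\prod_jO_j\circ\psi_j^{-1}$. Here $O_j$ is the outer function in $|\xi|>1$ whose modulus is given by $\tau$ on the $j$-th circle, with $O_j(\infty)>0$. Then $O[\tau]$ is single-valued in $\Om$, and
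\begin{align}\label{outer}
O[\tau](\infty)=\exp\int_X\log\tau\,dm,\qquad |O[\tau]|=q\tau\ \text{ on }X,
\end{align}
where $q$ is a positive continuous function on $K$. If $\tau\le1$, then $q\le1$. The Smirnov class $N^+$ consists of the quotients $f/O[\tau]$ with $f\in H^\infty(\Om)$.

Let $\cc A=\{\al\in\bb R^\ell:\sum\al_j=0\}$. For $\al\in\cc A$ there is a unique bounded harmonic function $h_\al$ in $\Om$ that is constant on each $K_j$, vanishes at infinity, and whose conjugate has period $2\pi\al_j$ around $K_j$. Let $v_\al=e^{h_\al}|_K$ and
\begin{align}\label{model}
\cc M_p(\al)=\inf\big\{\|v_\al M_p(F_+,F_-)\|_p:F\in N^+,\ F(\infty)=1\big\}.
\end{align}
Since $M_p$ is nondecreasing in the modulus of each argument, the infimum is unchanged if $F$ is required to be bounded: multiply $F$ by $O[\min(1,R/|F|)]$, normalize, and let $R\to\infty$. The function $\cc M_p$ is continuous, because $v_\al$ depends continuously on $\al$. If $\al\in\cc A\cap\bb Z^\ell$, then $e^{h_\al}$ is the modulus of an invertible element of $H^\infty(\Om)$. So $\cc M_p$ is a function on the torus $\cc A/(\cc A\cap\bb Z^\ell)$.

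Choose integers $n_j$ with $\sum n_j=n$ and $|n_j-n\mu_K(K_j)|\le1$. Let $\al_n=(n_j-n\mu_K(K_j))_{j=1}^\ell$ and $v_n=v_{\al_n}$. There is a single-valued analytic function $\phi_n$ in $\Om\setminus\{\infty\}$ with
\begin{align*}
\log|\phi_n|=ng_K+h_{\al_n},\qquad\phi_n(z)\sim(z/\ca(K))^n\ \text{ as }z\to\infty.
\end{align*}
For connected $K$ we have $\al_n=0$ and $\phi_n=\Phi^n$, where $\Phi=\psi^{-1}$. In general $|\phi_n|=v_n$ on $X$, $C^{-1}\le v_n\le C$, and by reflection
\begin{align}\label{phi}
\phi_n(xe^{\zeta/n})=\phi_n(x)\big(e^{b(x)\zeta}+o(1)\big)
\end{align}
uniformly for $x\in X$ and bounded $\zeta$ with $\Re\zeta\ge0$.

\begin{lemma}\label{Lem:osc}
Let $d\in\bb N$, let $\gamma\in L_\infty(m)$ vanish off $X_2$, and put $e_n=\gamma\,(\phi_n\circ\si/\phi_n)^d$. There are $u_n\in H^2(\Om)$ such that $\|u_n-e_n\|_{L_2(m)}\to0$ and $u_n\to0$ locally uniformly in $\Om$. In particular, $e_n\to0$ weakly in $L_2(m)$.
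\end{lemma}
\begin{proof}
Fix $s\in\bb R$ and a good set $E$ on which $\gamma$ is continuous. If $x$ and $xe^{is/n}$ lie in $E\cap X_2$, then \eqref{diff} gives
\begin{align*}
\si(xe^{is/n})=\si(x)\exp\big(-isr(x)/n+o(1/n)\big),\qquad r(x)=|\psi'(x)/\psi'(\si x)|.
\end{align*}
Put $\beta=d(b+r\,b\circ\si)>0$. By \eqref{phi}, $e_n(xe^{is/n})-e^{-is\beta(x)}e_n(x)\to0$ in measure, and so in $L_2(m)$.

Let $\chi(t)=\int\check\chi(s)e^{-ist}ds$ be a smooth function with values in $[0,1]$, equal to $1$ on $[2\delta,1/\delta]$ and supported in $[\delta,2/\delta]$. Define $u_n(x)=\int\check\chi(s)e_n(xe^{is/n})\,ds$. Then $u_n-\chi(\beta)e_n\to0$ in $L_2(m)$. On the $j$-th circle $u_n$ is a polynomial in $1/x$ containing only powers $x^{-k}$ with $k\ge\delta n$. Composed with $\psi_j^{-1}$, it tends to zero locally uniformly in the outer domain of $K_j$, and in particular on the other components. Add these $\ell$ functions and let $\delta\to0$ sufficiently slowly as $n\to\infty$.
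\end{proof}

For $F\in H^\infty(\Om)$ put $F^{[n]}=(F\phi_n)_++(F\phi_n)_-$. By the lemma, all nonzero powers of $\phi_n\circ\si/\phi_n$ tend weakly to zero on $X_2$. Approximating $t\mapsto|F_++F_-e^{it}|^p$ by its Fej\'er means, we obtain
\begin{align}\label{equi}
\|F^{[n]}\|_p^p-\|v_nM_p(F_+,F_-)\|_p^p\to0,\qquad0<p<\infty.
\end{align}

\section{Lower bounds}\label{Sec:Low}

Both results of this section depend on the following comparison of logarithmic potentials.

\begin{lemma}\label{Lem:log}
Let $\nu$ be a probability measure on $\bb C$ with $\int\log^+|\zeta|\,d\nu<\infty$. Suppose that
\begin{align}\label{logineq}
\int\log|\zeta+c|\,d\nu(\zeta)\ge\log\max(|a_1+c|,|a_2|)\quad\text{for a.e. }c\in\bb C.
\end{align}
Then $\int|\zeta|^pd\nu\ge M_p(a_1,a_2)^p$ for all $0<p<\infty$.
\end{lemma}
\begin{proof}
The right side of \eqref{logineq} is the mean of $\log|a_1+a_2e^{it}+c|$ over $t$. Averaging over $|c|=r$ and subtracting $\log r$ gives, for a.e.\ $r>0$,
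\begin{align*}
\int\log^+\frac{|\zeta|}r\,d\nu(\zeta)\ge\int_0^{2\pi}\log^+\frac{|a_1+a_2e^{it}|}r\,\frac{dt}{2\pi}.
\end{align*}
Now use $|\zeta|^p=p^2\int_0^\infty\log^+(|\zeta|/r)\,r^{p-1}dr$.
\end{proof}

On the real line the lemma gives a bound in every degree. It is attained by an interval.

\begin{theorem}\label{Thm:real}
For every non-polar compact set $K\subset\bb R$, $n\in\bb N$, and $0<p<\infty$,
\begin{align}
\big[W_{p,n}(\mu_K)\big]^p\ge M_p(1,1)^p=\frac{2^p}{\sqrt\pi}\frac{\Gamma(\frac{p+1}2)}{\Gamma(\frac p2+1)}.
\end{align}
\end{theorem}
\begin{proof}
As in \cite[Section~3]{AZ1}, let $\mathbf x:\bb D\to\Om$ be the universal covering map with $\mathbf x(0)=\infty$. Its boundary values carry $m$ to $\mu_K$. Let $\cc B$ be the Blaschke product with $|\cc B|=e^{-g_K\circ\mathbf x}$ and $(\mathbf x\cc B)(0)=\ca(K)$.

It suffices to consider monic $P$ with real coefficients. Then $f=\ca(K)^{-n}\cc B^nP\circ\mathbf x$ is in $H^\infty$ and $f(0)=1$. Since $P\circ\mathbf x$ is real on $\bb T$, we have $|f+c|=|f+\bar c\,\cc B^{2n}|$ there. Jensen's inequality for these two analytic functions gives $\int\log|f+c|\,dm\ge\log\max(|1+c|,1)$. Apply Lemma~\ref{Lem:log} to the distribution of $f$.
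\end{proof}

For a rectifiable set, Lemma~\ref{Lem:osc} takes the place of the reality of $P$, and the argument is carried out at almost every boundary point.

\begin{theorem}\label{Thm:low}
Let $0<p\le\infty$ and $S_p>0$. Suppose that along some sequence of degrees $\al_n\to\al$ and $P_n\in\cc P_n$ have bounded norms $\|P_n\|_p$. Then the functions $P_n/\phi_n$ form a normal family in $\Om$. If they converge to $F$, then $F\in N^+$ and
\begin{align}\label{low}
\liminf\|P_n\|_p\ge\|v_\al M_p(F_+,F_-)\|_p.
\end{align}
\end{theorem}
\begin{proof}
The case $p=\infty$ follows by applying the finite case with the weight $w^p$ and letting $p\to\infty$. So let $p<\infty$, $D=O[w_p]$, and $f_n=DP_n/\phi_n$. By \eqref{outer}, $|f_n|=qw_p|P_n|/v_n$ on $X$. Hence $f_n$ is bounded in $H^p(\Om)$. This gives normality and shows that $f=DF\in H^p(\Om)$.

Pass to a subsequence that realizes the limit inferior and generates a Young measure \cite{Bal89}. That is, there are probability measures $\nu_x$ on $\bb C$ such that $U(f_n)\to\int U\,d\nu_x$ weakly in $L_2(\om)$ for each continuous $U$ of logarithmic growth, and
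\begin{align}\label{young}
\liminf\int\varphi|f_n|^pd\om\ge\int\varphi(x)\int|\zeta|^pd\nu_x(\zeta)\,d\om(x)
\end{align}
for each bounded $\varphi\ge0$. Since $\si$ preserves null sets, $f_n\circ\si$ generates $\nu_{\si x}$.

Let $U(\zeta)=\log\max(|\zeta|,\eps)$. If functions $G_n$ are bounded in some $H^r(\Om)$, $r>0$, and converge locally uniformly to $G$, then
\begin{align}\label{weak}
\text{every weak limit of $U(G_n)$ on $X$ is at least $U(G)$ a.e.}
\end{align}
Indeed, $U(G_n)$ is bounded above in $\Om$ by the Poisson integral of its boundary values. Let $n\to\infty$ and then take radial limits.

Taking $G_n=f_n+c$ in \eqref{weak} gives $\int U(\zeta+c)\,d\nu_x\ge\log|f(x)+c|$ a.e. Next, $P_n$ has the same value on both sides of $K$. So on $X_2$ we have $f_n=e_n\,f_n\circ\si$, where
\begin{align*}
e_n=\frac{D}{D\circ\si}\,\frac{\phi_n\circ\si}{\phi_n},\qquad|e_n|=1.
\end{align*}
Therefore $|f_n+ce_n|=|f_n\circ\si+c|$ on $X_2$. Extend $e_n$ by zero, take $u_n$ from Lemma~\ref{Lem:osc}, and apply \eqref{weak} to $G_n=f_n+cu_n$. As $U$ is Lipschitz, we get $\int U(\zeta+c)\,d\nu_{\si x}\ge\log|f(x)|$ a.e.\ on $X_2$.

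Let $\eps\to0$ and use Fubini's theorem. For a.e.\ $x$ the measure $\nu_x$ satisfies \eqref{logineq} with $a_1=f(x)$ and $a_2=\mathbf1_{X_2}(x)f(\si x)$. Lemma~\ref{Lem:log} and \eqref{young} with $\varphi=(v_\al/q)^p$ now give \eqref{low}.
\end{proof}

\section{Upper bounds}\label{Sec:Up}

In this section we show that polynomials can realize any bounded competitor in \eqref{model}.

\begin{theorem}\label{Thm:up}
Let $F\in H^\infty(\Om)$, and let $u\ge0$ be a continuous function on $K$ with $|F_+|+|F_-|\le u$ a.e. There are polynomials $P_n(z)=F(\infty)(z/\ca(K))^n+\cdots$ in $\cc P_n$ such that
\begin{align}
|P_n|\le v_n(u+o(1))\ \text{ uniformly on }K,\qquad\|P_n-F^{[n]}\|_{L_1(\mu_K)}\to0.
\end{align}
\end{theorem}

For smooth sets such polynomials are usually obtained from weighted Faber polynomials. Here we argue by duality instead. Let $\la\perp\cc P_{n-1}$ be a measure on $K$ with $\|\la\|=1$, and put
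\begin{align*}
L=\ca(K)^{-n}\int z^nd\la,\qquad H(\xi)=\xi\psi'(\xi)\,\phi_n(\psi(\xi))\,\hat\la(\psi(\xi)).
\end{align*}
The function $H$ is considered on an annulus $1<|\xi|\le r_0$ around each circle, with $r_0>1$ so close to $1$ that the images of these annuli are disjoint and lie in $\Om$. All estimates below are uniform in $\la$.

\begin{lemma}\label{Lem:H}
There are constants $C$ and $T_*$ such that for all large $n$ we have $|L|\le C$ and, with $\cc I_n=(T_*,n\log r_0)$,
\begin{align}\label{Hbound}
\sup_{s\in\cc I_n}\int_X|H(xe^{s/n})|^{1/2}dm\le C,\qquad
m\Big\{x:\sup_{s\in\cc I_n}|H(xe^{s/n})|>\Lambda\Big\}\le\frac C{\sqrt\Lambda}.
\end{align}
\end{lemma}
\begin{proof}
Let $\la_j=\la|_{K_j}$. By the Bernstein--Walsh approximation theorem there is a polynomial $Q$ of degree at most $n/2$ with $|Q-\mathbf1_{K_j}|\le Ce^{-cn}$ on $K$. Let $N=\lfloor\delta n\rfloor$ with $\delta>0$ small. For $P\in\cc P_{N-1}$ we have $\|P\|_K\le C^N\|P\|_{K_j}$ and $\int PQ\,d\la=0$. Hence $|\int P\,d\la_j|\le e^{-cn/2}\|P\|_{K_j}$.

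By the Hahn--Banach theorem there is $\la_j'\perp\cc P_{N-1}$ on $K_j$ with $\|\la_j-\la_j'\|\le e^{-cn/2}$. On the circle $|\xi|=e^{1/N}$ we then have, by \eqref{koebe},
\begin{align*}
|(\hat\la\circ\psi_j)\psi_j'|\le|(\hat\la_j'\circ\psi_j)\psi_j'|+Cne^{-cn/2}+C|\psi_j'|.
\end{align*}
Since $\phi_n$ is bounded there and $\psi_j'\in H^1$, Theorem~\ref{Thm:cont} gives $\int_X|H(xe^{1/N})|^{1/2}dm\le C$.

The function $Z=\phi_n\hat\la\prod_j\psi_j'\circ\psi_j^{-1}$ is analytic in $\Om$, and $|Z\circ\psi|$ is comparable to $|H|$ on the annuli. Let $V_j$ be the Poisson integral, in $|\xi|>e^{1/N}$, of $|Z\circ\psi_j|^{1/2}$. Then $V_j(\infty)\le C$. By the maximum principle, $|Z|^{1/2}\le\sum_jV_j\circ\psi_j^{-1}$ outside the curves $\psi_j(e^{1/N}\bb T)$.

By Harnack's inequality, $|H|^{1/2}\le C(V_j+1)$ on the $j$-th annulus outside the circle $|\xi|=e^{1/N}$. This gives \eqref{Hbound} with $T_*=2/\delta$, the second part by the weak type estimate for the radial maximal function. Also $Z$ is bounded near infinity and $zZ(z)\to L\prod_j\ca(K_j)$, so $|L|\le C$.
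\end{proof}

Fix a good set $E$ and $\Lambda\ge1$. Let $E_\la$ be the set of $x\in E$ such that
\begin{align}\label{Ela}
|\la|(B(\psi(x),r))\le\Lambda r\quad(r>0),\qquad|H(xe^{s/n})|\le\Lambda\quad(s\in\cc I_n).
\end{align}
By Vitali's lemma, the points $\psi(x)$ at which the first condition fails are covered by discs whose radii add up to at most $5/\Lambda$. Thus (a) and \eqref{Hbound} give
\begin{align}\label{Esize}
m(E\setminus E_\la)\le C_E\Lambda^{-1/2}.
\end{align}
For $R>T>T_*$ consider the truncated Poisson kernel
\begin{align*}
k(\zeta)=\frac{2T}{T^2+|\zeta|^2}\min\big(1,(2-|\zeta|/R)_+\big).
\end{align*}
It is a nonincreasing function of $|\zeta|$, and $1-T/R\le\frac1{2\pi}\int k(is)\,ds\le1$. Define
\begin{align*}
k_n(x,z)=n\phi_n(x)\,e^{ib(x)\Im\zeta_n(x,z)}\,k(\zeta_n(x,z)).
\end{align*}

\begin{lemma}\label{Lem:local}
Given $E$, $\Lambda$, and $\eta\in(0,1)$, there are $T>T_*$ and $R>T/\eta$ such that for all large $n$,
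\begin{align}\label{local}
\Big|H(xe^{T/n})-\int k_n(x,z)\,d\la(z)\Big|\le\eta,\qquad x\in E_\la.
\end{align}
\end{lemma}
\begin{proof}
Fix $T$ and $R$. Consider any sequence of degrees $n\to\infty$, measures $\la=\la_n$, and points $x_n\in E_{\la_n}$. We may pass to subsequences, so assume that $b(x_n)\to b$.

Let $\nu_n$ be the image of $n\la_n$ under $\zeta_n(x_n,\cdot)$. By \eqref{Ela}, $|\nu_n|(B(0,r))\le C_E\Lambda r$, so we may assume that $\nu_n\to\nu$ vaguely. By (b), the support of $\nu_n$ eventually avoids each compact set disjoint from $i\bb R$, and $\nu$ is carried by $i\bb R$. By \eqref{diff}, $\Theta_n(\zeta):=\zeta_n(x_n,\psi(x_ne^{\zeta/n}))\to\zeta$ locally uniformly in $\Re\zeta>0$. A change of variables gives
\begin{align}\label{blow}
H(x_ne^{\zeta/n})=\phi_n(x_ne^{\zeta/n})\,\hat\nu_n(\Theta_n(\zeta))\,\Theta_n'(\zeta).
\end{align}
By \eqref{phi} and \eqref{Ela}, it follows that $\limsup|\hat\nu_n(\Theta_n(s))|\le C\Lambda e^{-bs}$ for real $s>T_*$.

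Partial fractions give
\begin{align*}
\hat\nu_n(\zeta)=(T^2-\zeta^2)\int\frac{d\nu_n(y)}{(\zeta-y)(T^2-y^2)}+l_n(\zeta),
\end{align*}
where $l_n$ is a polynomial of degree at most one. By the growth bound on $\nu_n$, the integrals converge locally uniformly in $\Re\zeta>0$ to the corresponding integral against $\nu$. Evaluating at two points $\Theta_n(s)$ shows that $l_n$ is bounded, so we may assume $l_n\to l$. Thus $\hat\nu_n\to A$ locally uniformly in $\Re\zeta>0$, where $A(T)=l(T)$ and $A(s)=O(e^{-bs})$ as $s\to+\infty$.

Put $\varphi(t)=\int e^{ty}(T^2-y^2)^{-1}d\nu(y)$. For $s>T$ and a suitable constant $c_0$,
\begin{align*}
\frac{A(s)}{T^2-s^2}=\int_0^\infty e^{-st}\Delta(t)\,dt,\qquad
\Delta(t)=\varphi(t)-\frac{A(T)}{2T}e^{Tt}-c_0e^{-Tt}.
\end{align*}
Hence the entire function $\int_0^be^{(b-t)s}\Delta(t)\,dt$ of exponential type is bounded on the positive axis. It is also bounded for $\Re s\le0$ and tends to zero as $s\to-\infty$. By the Phragm\'en--Lindel\"of principle it vanishes identically, so $\Delta=0$ on $[0,b]$. Eliminating $c_0$ from $\Delta(0)=\Delta(b)=0$, we get
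\begin{align*}
(e^{bT}-e^{-bT})A(T)=2T\big(\varphi(b)-e^{-bT}\varphi(0)\big).
\end{align*}
On $i\bb R$ we have $T^2-y^2=T^2+|y|^2$, so $2T|\varphi|\le C_E\Lambda$. Therefore
\begin{align*}
\Big|e^{bT}A(T)-\int e^{ib\Im y}k(y)\,d\nu(y)\Big|\le C_E\Lambda\big(e^{-bT}+T/R\big).
\end{align*}
By \eqref{blow} and vague convergence, the left side is the limit of the left side of \eqref{local} divided by $|\phi_n(x_n)|$. Since $b\ge\min_Xb>0$, it remains to take $T$ and $R/T$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:up}]
For $\delta>0$ consider the convex set
\begin{align*}
\cc U_n=\big\{f\in C(K):|f|\le v_n(u+\delta),\ \|f-F^{[n]}\|_{L_1(\mu_K)}\le\delta\big\}.
\end{align*}
We claim that for all large $n$ and every $\la$ as above there is $f\in\cc U_n$ with
\begin{align}\label{claim}
\Big|\int f\,d\la-F(\infty)L\Big|\le\delta.
\end{align}
By the Hahn--Banach separation theorem, the claim implies that the distance in $C(K)$ between $\cc U_n$ and $F(\infty)(z/\ca(K))^n+\cc P_{n-1}$ is at most $\delta$. As $\delta$ is arbitrary, this proves the theorem.

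Let $\eta>0$ be small. Choose a good set $E$ with $m(X\setminus E)<\eta$ on which $F$ is continuous and $|F_+|+|F_-|\le u$. By \eqref{Esize} choose $\Lambda$ so that $m(X\setminus E_\la)<2\eta$. Then take $T,R$ from Lemma~\ref{Lem:local}. The constants $C$ below depend only on $K$ and $F$.

Put $\tau=1$ on $E_\la$ and $\tau(x)=\min(1,1/|H(xe^{T/n})|)$ elsewhere. By \eqref{Hbound} and the Cauchy--Schwarz inequality, $\int|\log\tau|\,dm\le C\eta^{1/2}$. Let $G$ be the function $O[\tau]$ formed with the maps $\psi_j(e^{T/n}\xi)$ in place of $\psi_j(\xi)$. It is analytic outside the curves $\psi_j(e^{T/n}\bb T)$, and we write $G(x)$ for its boundary value at $\psi(xe^{T/n})$.

Each factor of $G$ has modulus at most $1$ and is at least $1-C\eta^{1/2}$ at infinity. So it is within $C\eta^{1/4}$ of $1$ in $L_2(m)$ on its own curve, and uniformly on the other curves. Thus
\begin{align}\label{G}
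|G|\le\tau\ \text{ on }X,\qquad|1-G(\infty)|\le C\eta^{1/2},\qquad\|1-\mathbf1_{E_\la}G\|_{L_1(m)}\le C\eta^{1/4}.
\end{align}
Define the continuous function
\begin{align*}
f(z)=\int_{E_\la}F(x)G(x)k_n(x,z)\,dm(x),\qquad z\in K.
\end{align*}

Cauchy's theorem, applied to $FG\phi_n\hat\la$, gives
\begin{align*}
F(\infty)G(\infty)L=\int_XF(xe^{T/n})\,G(x)\,H(xe^{T/n})\,dm(x).
\end{align*}
Off $E_\la$ we have $|GH|\le1$, so this part contributes at most $C\eta$. On $E_\la$ we have $|H|\le\Lambda$, so replacing $F(xe^{T/n})$ by $F(x)$ costs $o(1)$. Now \eqref{local}, \eqref{G}, and $|L|\le C$ show that the left side of \eqref{claim} is at most $C\eta^{1/2}+o(1)$.

If $f(z)\ne0$, then $|\zeta_n(y,z)|\le2R$ for some $y\in E$. By (c) and the continuity of $F|_E$ and $u$,
\begin{align*}
|f(z)|\le v_n(z)\sum_{y'\in\{y,\si y\}}\frac{|F(y')|}{2\pi}\int k(\zeta_n(y',z)-is)\,ds+o(1)\le v_n(z)u(z)+o(1).
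\end{align*}
Similarly, for $z=\psi(y)$ with $y\in E$, (c) and \eqref{phi} give
\begin{align*}
f(z)=\sum_{y'\in\{y,\si y\}}F(y')\phi_n(y')J(y')+o(1),\qquad
J(x)=\frac1{2\pi}\int k(is)\,(\mathbf1_{E_\la}G)(xe^{is/n})\,ds.
\end{align*}
By \eqref{G}, $|J|\le1$ and $\|1-J\|_{L_1(m)}\le C\eta^{1/4}$. The measure $Y\mapsto\int(\mathbf1_{Y,+}+\mathbf1_{Y,-})\,d\mu_K$ on $X$ is finite and absolutely continuous with respect to $m$. Hence $\int(|(1-J)_+|+|(1-J)_-|)\,d\mu_K$ is as small as we wish when $\eta$ is small. Off $\psi(E)$ the functions $f$ and $F^{[n]}$ are bounded, and $\mu_K(K\setminus\psi(E))\le C\eta$. So for small $\eta$ and large $n$ we have $f\in\cc U_n$ and \eqref{claim}.
\end{proof}

\section{Asymptotics of the Widom factors}\label{Sec:Asym}

We now combine the two bounds, first for an arbitrary number of components.

\begin{theorem}\label{Thm:sys}
Let $K$ be a rectifiable set, $0<p\le\infty$, and $S_p>0$. Then
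\begin{align}\label{sys}
\lim_{n\to\infty}\big(W_{p,n}-\cc M_p(\al_n)\big)=0.
\end{align}
The limit points of $W_{p,n}$ are exactly the values of $\cc M_p$ on the closed subgroup of $\cc A/(\cc A\cap\bb Z^\ell)$ generated by $\al_1$. Along any subsequence with $\al_n\to\al$, the functions $T_n/(\ca(K)^n\phi_n)$ form a normal family in $\Om$, and every limit function is a minimizer in \eqref{model}.
\end{theorem}
\begin{proof}
Consider a subsequence with $\al_n\to\al$. Let $F\in H^\infty(\Om)$, $F(\infty)=1$, and $A=\|v_\al M_p(F_+,F_-)\|_p$. Fix $\eps\in(0,1)$. For a function $0\le\tau\le1$ on $K$ with $\int|\log\tau|\,d\mu_K<\eps$, put $F_\tau=F\,O[\tau]/O[\tau](\infty)$. By \eqref{outer}, $|F_\tau|\le e^{C\eps}\tau|F|$ on $X$.

Let $p<\infty$. Choose a compact set $Z\subset K$ with $\mu_K(Z)=0$ and $\mu_s(K\setminus Z)<\eps$, and a continuous $\tau$ as above with $\tau=\eps$ on $Z$. Apply Theorem~\ref{Thm:up} to $F_\tau$ with $u=2e^{C\eps}\tau\sup|F|$. The polynomials $P_n$ are uniformly bounded on $K$, and $P_n-F_\tau^{[n]}\to0$ in measure. By \eqref{equi},
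\begin{align*}
\limsup\int|P_n|^pd\mu\le e^{Cp\eps}A^p+C'(\eps^p+\eps),
\end{align*}
where $C'$ does not depend on $\eps$.

Let $p=\infty$. By upper semicontinuity there is a positive continuous function $\tilde w\ge w$ with $\int\log(\tilde w/w)\,d\mu_K<\eps$. Take $\tau=w/\tilde w$ and apply Theorem~\ref{Thm:up} to $F_\tau$ with $u=e^{C\eps}A/(v_\al\tilde w)$. This gives $\limsup\|wP_n\|_K\le e^{C\eps}A$.

In both cases $\ca(K)^nP_n$ is monic. Letting $\eps\to0$ and minimizing over $F$, we obtain $\limsup W_{p,n}\le\cc M_p(\al)$.

Conversely, $\|T_n\|_p\le\ca(K)^nW_{p,n}$. So Theorem~\ref{Thm:low} applies to $T_n/\ca(K)^n$, and each limit function equals $1$ at infinity. Hence $W_{p,n}\to\cc M_p(\al)$ along the subsequence, and the limit functions are minimizers. Since $\al_n$ is bounded and $\cc M_p$ is continuous, \eqref{sys} follows. The description of the limit points follows from $\al_n=n\al_1$ on the torus.
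\end{proof}

For connected $K$ the problem \eqref{model} can be solved explicitly. Let $0<\te<1$. By Hardy's convexity theorem, $\log M_p(e^t,1)-\te t$ is convex in $t$. It is real analytic for $t\ne0$ and tends to $+\infty$ as $t\to\pm\infty$, so it has exactly one minimum point. Hence the infimum in \eqref{Mp} is attained at a unique pair with $M_p(a_1,a_2)=1$. By symmetry we may write this pair as $(a_p(\te),a_p(1-\te))$. We set $a_p(1)=1$ and $a_p(0)=0$. For example, $a_\infty(\te)=\te$ and $a_2(\te)=\sqrt\te$.

Since $1\le c_p\le M_p(1,1)\le2$ and $a_p\le1$, formula \eqref{disint} shows that for $S_p>0$ there is an outer function $F_p$ in $\Om$ with $F_p(\infty)=1$ and
\begin{align}\label{Fp}
|F_{p,+}|=S_p\,\cc E_p(K)\frac{a_p(\te)}{w_p},\qquad|F_{p,-}|=S_p\,\cc E_p(K)\frac{a_p(1-\te)}{w_p}.
\end{align}

\begin{theorem}\label{Thm:conn}
Let $K$ be a connected rectifiable set and $0<p\le\infty$. For every finite measure $\mu$ on $K$ if $p<\infty$, and for every upper semicontinuous weight $w$ if $p=\infty$,
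\begin{align}\label{conn}
\lim_{n\to\infty}W_{p,n}=S_p\,\cc E_p(K).
\end{align}
If $S_p>0$, then $T_n/(\ca(K)\Phi)^n\to F_p$ locally uniformly in $\Om$.
\end{theorem}
\begin{proof}
Suppose that $S_p>0$. Let $F\in N^+$, $F(\infty)=1$, and $M=M_p(F_+,F_-)$. By \eqref{disint}, \eqref{Mp}, and Jensen's inequality,
\begin{align*}
0\le\int_X\log|F|\,d\om\le\int_K\log\frac M{c_p(\te)}\,d\mu_K\le\log\frac{\|M\|_p}{S_p\,\cc E_p(K)}.
\end{align*}
Equality holds throughout if and only if $F$ is outer, $(|F_+|,|F_-|)$ is a.e.\ proportional to $(a_p(\te),a_p(1-\te))$, and $w_pM$ is a.e.\ constant. These conditions say that $F=F_p$. Thus $\cc M_p(0)=S_p\cc E_p(K)$, the minimizer is unique, and both assertions follow from Theorem~\ref{Thm:sys}.

If $S_p=0$, apply \eqref{conn} to $\mu+\eps\mu_K$, respectively $w+\eps$, and let $\eps\to0$.
\end{proof}

\begin{corollary}
For every connected rectifiable set $K$,
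\begin{align*}
\lim_{n\to\infty}W_{\infty,n}(K)=\lim_{n\to\infty}\big[W_{2,n}(\mu_K)\big]^2
=\exp\Big[-\int\big(\te\log\te+(1-\te)\log(1-\te)\big)d\mu_K\Big].
\end{align*}
The limit lies in $[1,2]$. It equals $1$ if and only if almost every point of $K$ is one-sided, as happens for every rectifiable Jordan curve. It equals $2$ if and only if $\te=1/2$ a.e.
\end{corollary}
\begin{proof}
We have $M_\infty(a_1,a_2)=a_1+a_2$ and $M_2(a_1,a_2)^2=a_1^2+a_2^2$ for $a_1,a_2\ge0$. The weighted arithmetic-geometric mean inequality gives $c_\infty(\te)=c_2(\te)^2=\te^{-\te}(1-\te)^{\te-1}$. This function equals $1$ only at $\te=0,1$, and it attains its maximum $2$ only at $\te=1/2$.
\end{proof}

The condition $\te=1/2$ says that the two normal derivatives of $g_K$ agree. So the last statement confirms, for connected rectifiable sets, the link between the $S$-property and the limit $2$ proposed in \cite{CER}.

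Finally, rectifiability cannot simply be omitted. For small $c\ne0$ the Julia set $K$ of $z^2+c$ is a Jordan curve that is not a circle, and it is its own pre-image under this polynomial. By \cite[Theorems~3.3 and~4.2]{AZ2},
\begin{align*}
W_{\infty,2^k}(K)\ge W_{2,2^k}(\mu_K)=W_{2,1}(\mu_K)>1,\qquad k\in\bb N.
\end{align*}
Every point of $K$ is one-sided, so \eqref{conn} would give the limit $1$.

\end{document}
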